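\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\val}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Best Rational Approximation beyond $S$-curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gonchar--Rakhmanov theorem gives the rate of best rational approximation to Cauchy integrals with an exponentially varying weight, provided that the contour can be deformed into an $S$-curve. The method does not apply when the weight is a sum of several exponentials, because the external field is then not harmonic.

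We replace the $S$-curve by a subharmonic family of non-archimedean norms, called an $S$-norm. We prove that an $S$-norm exists and is unique for a wide class of weights, including sums of exponentials whose phases and amplitudes are multivalued with a polar singular set. It determines the exact rate of approximation on any regular compact set with connected complement, and the pole distribution of a near-best sequence.

As an application we solve Rakhmanov's problem on sums of exponentials on the half-line. The $n$-th root of the error of best approximation has a limit, and this limit is not determined by the external field. The limit exists also for a large class of entire solutions of linear differential equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Rational approximation and $S$-curves}

\subsection{Introductory example}

For a function $f$ on a compact set $E\subset\overline\C$ let
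\[
\rho_k(f,E)=\inf_{\deg r\le k}\|f-r\|_E ,
\]
where $r$ is rational and the norm is uniform. Put $\R_+=[0,\infty]$. The solution of the ``$1/9$-problem'' by A.~A.~Gonchar and E.~A.~Rakhmanov \cite{GR} states that
\begin{equation}\label{ninth}
\lim_{k\to\infty}\rho_k(e^{-x},\R_+)^{1/k}=\rho_*=1/9.289\ldots
\end{equation}
In \cite[Section 6.5]{Ra} Rakhmanov asked whether the limit exists for
\begin{equation}\label{sum}
f(x)=\sum_{j=1}^m c_je^{-\lambda_jx},\qquad 0<\lambda_1<\dots<\lambda_m,\quad c_j\in\C\setminus\{0\},
\end{equation}
and how to construct near-best approximants. He observed that interpolation leads to an $S$-problem in an external field which depends only on $\lambda_1/\lambda_m$ and fails to be harmonic on the whole imaginary axis. His existence theorem does not cover such fields, and the problem was left open. We prove the following.

\begin{theorem}\label{thmA}
Let $f\not\equiv0$ be an entire solution of a linear differential equation with polynomial coefficients. Suppose that for some $\alpha>0$ every solution of the equation is $O(\exp(C|z|^\alpha))$ as $z\to\infty$ in any sector, and that $f(x)=O(\exp(-cx^\alpha))$ as $x\to+\infty$, with $c>0$. Then the limit
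\[
\rho(f)=\lim_{k\to\infty}\rho_k(f,\R_+)^{1/k}
\]
exists, and $0<\rho(f)<1$.
\end{theorem}

The theorem covers all sums $\sum p_j(x)e^{-\lambda_jx}$ with polynomial coefficients and complex exponents, $\Re\lambda_j>0$. It also covers sums of Gaussians, $\operatorname{Ai}(x)$, $\operatorname{erfc}(x)$ and $e^{-x}J_0(x)$.

\begin{theorem}\label{thmB}
For the function \eqref{sum} we have $\rho(f)\le\rho_*^{1/m}$. For fixed $m$,
\[
\rho(f)\to\rho_*^{1/m}\quad\text{as}\quad\min_j\lambda_{j+1}/\lambda_j\to\infty,
\]
uniformly in the coefficients $c_j$.
\end{theorem}

Thus, for large $\lambda$, the functions $e^{-x}+e^{-\lambda^2x}$ and $e^{-x}+e^{-\lambda x}+e^{-\lambda^2x}$ have the same external field and different rates. No extremal problem stated in terms of this field alone can give $\rho(f)$.

\subsection{The Gonchar--Rakhmanov theorem}

Let $\Omega=\overline\C\setminus E$ be a domain with Green function $g(z,t)$, and let $V^\mu(z)=\int g(z,t)\,d\mu(t)$. Formula \eqref{ninth} comes from a general theorem on sequences
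\begin{equation}\label{cauchy}
f_n(z)=\frac1{2\pi i}\int_\Gamma\frac{w_n(t)\,dt}{z-t},\qquad\Gamma\subset\Omega .
\end{equation}
Let $w_n=\psi e^{-2n\Phi}$, where $\psi$ and $\Phi$ are analytic, and put $\varphi=\Re\Phi$. The equilibrium measure $\mu$ of $\Gamma$ in the field $\varphi$ is the unit measure such that, for some constant $s$,
\begin{equation}\label{equil}
V^\mu+\varphi=s/2\ \text{ on }\supp\mu,\qquad V^\mu+\varphi\ge s/2\ \text{ on }\Gamma .
\end{equation}
The contour is an $S$-curve if, outside a closed polar set, $\supp\mu$ is locally an analytic arc on which the derivatives in the two normal directions agree:
\begin{equation}\label{Sprop}
\frac{\partial}{\partial n_+}(V^\mu+\varphi)=\frac{\partial}{\partial n_-}(V^\mu+\varphi).
\end{equation}
It is proved in \cite{GR} that, if $E$ is a finite union of continua and $\Gamma$ is an $S$-curve with $\Omega\setminus\supp\mu$ connected, then $\rho_n(f_n,E)^{1/n}\to e^{-s}$. The proof develops the method of H.~Stahl \cite{St}. The case $\Phi=0$ gives the Gonchar--Stahl $\rho^2$-theorem.

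\subsection{The existence problem}

To apply this theorem one has to find an $S$-curve among the admissible deformations of $\Gamma$. For harmonic fields this is done by the max--min energy method, under conditions on the class of contours; see \cite{KR,Ra} and, for the logarithmic kernel, \cite{KS}. Later results on best approximation include sharp constants \cite{Ap}, the extension of \eqref{ninth} to $r_0+r_1e^{-x}$ with rational $r_0,r_1$ \cite{SS} (see also \cite{Sc}), and the distribution of poles of optimal approximants \cite{BSY,XZ}. In all of these the weight has at most one phase.

Our main result, Theorem~\ref{main}, allows any number of phases. It makes no assumption on the existence or geometry of an extremal contour.

\section{An existence and uniqueness theorem}

From now on $E$ is a nonpolar compact set whose complement $\Omega$ is connected and regular for the Dirichlet problem. We assume that $\infty\in E$. This is no restriction, since a M\"obius map changes \eqref{cauchy} only by a constant. By $e$ we denote a relatively closed polar subset of $\Omega$. Constants $C$ do not depend on $n$.

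\subsection{WKB fields}

We work with sequences $a=(a_n)$ of meromorphic functions and identify two sequences that coincide for large $n$. Put
\[
\val a=\lim_{n\to\infty}\frac1n\log|a_n|
\]
if the limit exists locally in planar measure, and $\val0=-\infty$.

\begin{definition}
A countable ring $R$ of sequences of holomorphic functions in a disc $U$ is a \emph{WKB ring} if it is graded by an additive group $\mathcal H$ of harmonic functions in $U$,
\[
R=\bigoplus_{h\in\mathcal H}R_h,\qquad R_hR_{h'}\subset R_{h+h'},
\]
in such a way that each $R_h$ contains an invertible element $t_h$ of $R$, and $n^{-1}\log|a_n|\to h$ in $L^1_{\rm loc}(U)$ for each nonzero $a\in R_h$.
\end{definition}

Distinct harmonic functions agree only on a null set. So for $a=\sum a_h$ with $a_h\in R_h$ we have $\val a=\max\{h:a_h\ne0\}$. Hence $R$ has no zero divisors, $\val a$ exists for every $a$ in its field of fractions, and almost everywhere
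\[
\val{ab}=\val a+\val b,\qquad\val{a+b}\le\max(\val a,\val b).
\]

A \emph{WKB field} $K$ on $\Omega\setminus e$ is given by a countable cover of $\Omega\setminus e$ by discs $U$, with WKB rings $R_U$ whose fields of fractions have the same restrictions to the intersections $U\cap U'$. Thus $K$ is a locally constant sheaf of countable fields. Its monodromy is arbitrary.

Let $\Gamma\subset\Omega$ be a finite union of smooth compact oriented arcs that meet only at their endpoints. We include the endpoints in $e$. A sequence $w=(w_n)$ on $\Gamma$ with $|w_n|\le e^{Cn}$ is a \emph{WKB weight} if each point of $\Gamma\setminus e$ has a neighborhood in which the $w_n$ are holomorphic, satisfy a bound of the same form, and define a section of $K$.

\begin{example}\label{ex}
Let $\psi_j,\Phi_j$ be finitely many analytic elements that can be continued along every path in $\Omega\setminus e$. Assume that an integer combination of branches of the $\Phi_j$ has zero real part only if it is a constant in $2\pi i\mathbb Z$. Let $R_U$ be generated by all branches in $U$ of $\psi_j$ and of $e^{\pm n\Phi_j}$. Then $R_0$ consists of constant sequences, and $R_h=e^{n\Phi}R_0$, where $\Phi$ is an integer combination with $\Re\Phi=h$. We obtain a WKB field. So
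\[
w_n=\sum_j\psi_je^{n\Phi_j}
\]
is a WKB weight whenever the chosen branches are bounded on $\Gamma$. So is any quotient of such sums that is holomorphic and $O(e^{Cn})$ near $\Gamma$. Different expressions may be used on different arcs.
\end{example}

\subsection{$S$-norms}

Let $w$ be a WKB weight and let $f=(f_n)$ be given by \eqref{cauchy}. Consider the row vectors
\[
p=(1,f),\qquad q=(0,1).
\]
Near a point of $\Gamma\setminus e$ we can deform the contour and continue $f$ from either side. The two continuations $f_\pm$ are $O(e^{Cn})$ and differ by $\pm w$. By a \emph{branch} of $p$ in a disc $D\subset\Omega\setminus e$ we mean $(1,f)$ or $p_\pm=(1,f_\pm)$, provided that it is holomorphic and $O(e^{Cn})$ in $D$.

Since $w$ belongs to $K$, the space
\[
M=Kp+Kq
\]
does not depend on the branch. It is a locally constant sheaf of two-dimensional $K$-spaces on $\Omega\setminus e$. For $\xi,\eta\in M$ we write $\xi\wedge\eta\in K$ for their determinant, so that $p\wedge q=1$.

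\begin{definition}\label{Snorm}
An \emph{$S$-norm of level $s\in\R$} assigns to each nonzero local section $\xi$ of $M$ a real function $u_\xi$, defined almost everywhere and compatibly with restrictions, so that the following conditions hold (with $u_0=-\infty$).
\begin{enumerate}
\item[(i)] For $a\in K$ and $\xi,\eta\in M$,
\[
u_{a\xi}=\val a+u_\xi,\qquad u_{\xi+\eta}\le\max(u_\xi,u_\eta),\qquad u_\xi+u_\eta\ge\val{\xi\wedge\eta}.
\]
\item[(ii)] If $p$ is a branch in $D\subset U$ and $a,b\in R_U$ are not both zero, then $u_{ap+bq}$ is subharmonic in $D$.
\item[(iii)] The functions $u_p$ and $u_q$ are bounded above in $\Omega\setminus\Gamma$, and
\[
\limsup_{z\to\partial\Omega}u_p(z)\le-s/2,\qquad\limsup_{z\to\partial\Omega}u_q(z)\le s/2 .
\]
\end{enumerate}
\end{definition}

Since $u_q\ge-u_p$, the function $u_q$ is bounded and tends to $s/2$ at $\partial\Omega$. In particular it extends subharmonically across $e$. Therefore
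\[
u_q=s/2-V^\mu
\]
for a positive measure $\mu$ in $\Omega$. We call $\mu$ the \emph{measure of the $S$-norm}.

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $f_n$ be the Cauchy integrals \eqref{cauchy} of a WKB weight. For every $s\in\R$ there is exactly one $S$-norm of level $s$. Its measure $\mu_s$ has finite mass $N(s)$, and the following assertions hold.
\begin{enumerate}
\item[(a)] If rational functions $r_n$ satisfy
\begin{equation}\label{err}
\limsup_{n\to\infty}\|f_n-r_n\|_E^{1/n}\le e^{-s},
\end{equation}
then $\liminf n^{-1}\deg r_n\ge N(s)$. The same is true along subsequences.
\item[(b)] There are rational functions $r_n$ satisfying \eqref{err} such that $n^{-1}\deg r_n\to N(s)$, and the counting measures of their poles, divided by $n$, converge weak-star to $\mu_s$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The function $N$ is nondecreasing. At each of its points of continuity
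\[
\lim_{n\to\infty}\frac1n\min\{k:\rho_k(f_n,E)\le e^{-ns}\}=N(s).
\]
For all $\theta>0$ outside a countable set,
\[
\lim_{n\to\infty}\rho_{[\theta n]}(f_n,E)^{1/n}=e^{-s(\theta)},\qquad s(\theta)=\sup\{s:N(s)<\theta\}.
\]
\end{corollary}

Indeed, (b) at level $s'>s$ and (a) at level $s$ show that $N(s)\le N(s')$. They also show that all limit points in the first formula lie between these two numbers. The second formula follows in the same way unless $N=\theta$ on an interval.

We make some comments on the hypotheses. In \cite{GR} the weight has to be analytic only near the given $S$-curve. Here no curve is given, and we assume continuation outside a polar set, as in the $\rho^2$-theorem. An assumption of this kind is needed, since the limit need not exist for lacunary series. The arithmetic condition in Example~\ref{ex} excludes factors such as $1+e^{i\pi n}$. The theorem makes no assertion about the geometry of $\supp\mu_s$, and in general it gives no closed formula for $N(s)$.

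\subsection{Outline of the proof}

A matrix spectral factorization produces, for each $n$, a Hermitian norm on row vectors whose logarithm is subharmonic on holomorphic sections. Every limit of these logarithms, divided by $n$, is an $S$-norm. The same factorization gives (a) and (b). So the main point is uniqueness. It is obtained from the \emph{defect}
\begin{equation}\label{defect}
\delta=\inf\{u_\xi+u_\eta-\val{\xi\wedge\eta}:\ \xi,\eta\in M,\ \xi\wedge\eta\ne0\}\ge0 .
\end{equation}

\begin{theorem}\label{thmD}
The defect of an $S$-norm coincides almost everywhere with a subharmonic function in $\Omega\setminus e$.
\end{theorem}

By the maximum principle the defect is then zero. Uniqueness follows on applying this to the maximum of two $S$-norms.

We first prove the analogue of Theorem~\ref{thmD} for constant coefficients, in any dimension (Lemma~\ref{filt}). In dimension two this is a form of a lemma of Eremenko and Sodin \cite{ES}. Our proof is different from theirs and uses sup-convolution, a standard tool for viscosity solutions \cite{CIL}. We then pass to variable coefficients by means of almost invariant finite-dimensional spaces, in the spirit of Steinmetz's treatment of moving targets \cite{Ste}. The extension of boundary norms by subharmonic families goes back to complex interpolation; see \cite{CS}. The description of exponential asymptotics by non-archimedean norms, that is, by maps to buildings, appears in \cite{KNPS}. The proofs are in Section~\ref{proofs}.

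\section{$S$-norms and $S$-curves}

We check that for a single phase Definition~\ref{Snorm} extends the classical notion. This section is not used later.

\begin{lemma}
Let $w_n=\psi e^{-2n\Phi}$, $\psi\not\equiv0$, be a weight as in Example~\ref{ex}. Suppose that a positive measure $\mu$ on $\Gamma$ has a bounded potential and satisfies \eqref{equil} and the $S$-property \eqref{Sprop}. Then $\mu=\mu_s$.
\end{lemma}

\begin{proof}
Put $\omega=s/2-\varphi-V^\mu$. In $\Omega\setminus\Gamma$ define
\begin{equation}\label{model}
u_{ap+bq}=\max\bigl(\val a+V^\mu-s/2,\ \val b-V^\mu+s/2\bigr).
\end{equation}
Only condition (ii) near $\Gamma$ needs a proof. The functions involved are locally bounded, so we may disregard a closed polar set. Near $\Gamma$ we have $u_p=-\varphi-\omega$ and $u_{wq}=-\varphi+\omega$. Hence formula \eqref{model} defines the same norm with $p=p_+$ and with $p=p_-$ wherever $\omega\le0$.

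Near a point of $\Gamma\setminus\supp\mu$ the function $\omega$ is harmonic, and $\omega\le0$ on $\Gamma$. Except at isolated critical points, the set $\{\omega>0\}$ is locally empty or lies on one side of $\Gamma$. The formula from that side then holds in a full neighborhood, and (ii) follows.

Near a regular point of $\supp\mu$, let $\hat\omega$ be equal to $\omega$ on the $+$ side and to $-\omega$ on the $-$ side. By \eqref{equil} and \eqref{Sprop} it is harmonic. Since $\mu$ is positive, $\omega>0$ on both sides near every noncritical point of $\hat\omega$. There $u_{p_\pm}=-\varphi\mp\hat\omega$ are harmonic, and their sum is $\val{p_+\wedge p_-}$. By (i),
\[
u_{ap_++bp_-}=\max(\val a+u_{p_+},\ \val b+u_{p_-}).
\]
This gives (ii), because $wq=\pm(p_+-p_-)$ and $\val w$ is harmonic. So \eqref{model} is the unique $S$-norm of level $s$.
\end{proof}

\section{Best rational approximations on the half-line}

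Here $E=\R_+$ and $\Omega=\C\setminus[0,\infty)$. Put
\[
k(\sigma)=\min\{k:\rho_k(f,\R_+)\le e^{-\sigma}\}.
\]
By monotonicity, if $k(\sigma)/\sigma\to b\in(0,\infty)$, then $\rho(f)$ exists and equals $e^{-1/b}$.

\subsection{Existence of the limit in Theorem~\ref{thmA}}\label{half}

Put $w_n(z)=f(n^{1/\alpha}z)$. Then $\rho_k(w_n,\R_+)=\rho_k(f,\R_+)$. By the Phragm\'en--Lindel\"of principle, $f(z)=O(\exp(-c'|z|^\alpha))$ in a sector around the positive axis. So $w_n$ is represented on $\R_+$ by its Cauchy integral over the curve $\dist(z,\R_+)=1$. Let $\Gamma$ be the part of this curve in a large fixed disc. The integrals \eqref{cauchy} then satisfy
\begin{equation}\label{trunc}
\|w_n-f_n\|_{\R_+}\le e^{-3n}\quad\text{for large }n .
\end{equation}

We show that $w$ is a WKB weight. For the functions \eqref{sum} this is Example~\ref{ex}. In general we use the following facts \cite[Chapters 3 and 7]{PS}. The equation has a formal fundamental matrix
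\[
\widehat A(x)\,x^\Lambda\,e^{P(x)}
\]
at infinity. Here $\widehat A$ is a formal Laurent series in $x^{-1/d}$, and $\Lambda$ is a constant matrix in Jordan form. The matrix $P$ is diagonal, and its entries $P_j$ are polynomials in $x^{1/d}$ without constant terms. The entries of $\widehat A$ are multisummable. Thus every direction lies inside a sector in which summation is a homomorphism of $\C[x^{\pm1/d}]$-algebras, from the algebra generated by these entries to holomorphic functions. Each sum has the given series as its asymptotic expansion, and the sum $A$ of $\widehat A$ gives a true fundamental matrix $Ax^\Lambda e^P$. Our growth hypothesis implies $\deg P_j\le\alpha$.

Cover $0\le\arg x\le2\pi$ by finitely many such sectors. On their overlaps the fundamental matrices differ by constant right factors. Choose a countable subfield of $\C$ containing the entries of these factors and the coordinates of $f$ in each fundamental system. For a disc $U\Subset\Omega$ lying inside one sector, let $R_U$ be generated over this subfield by
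\[
x^{\pm1/d},\quad\log x,\quad x^{\pm\lambda},\quad e^{\pm P_j(x)},\quad\text{the entries of }A(x),\qquad x=n^{1/\alpha}z,
\]
where $\lambda$ runs over the eigenvalues of $\Lambda$. These rings contain $w$, and their fields of fractions agree on overlaps. A monomial contains a factor $e^{Q(x)}$, where $Q$ is an integer combination of the $P_j$. We give it the degree $\Re(\gamma z^\alpha)$, where $\gamma$ is the coefficient of $x^\alpha$ in $Q$.

It remains to see that $n^{-1}\log|a_n|\to0$ in $L^1_{\rm loc}$ for every nonzero $a$ of degree zero. Clearly $|a_n|\le e^{o(n)}$, so convergence in measure is enough. Write
\[
a=\sum e^{Q(x)}x^\lambda(\log x)^lA_{Q,\lambda,l}(x),\qquad\deg Q<\alpha,
\]
with the exponents $\lambda$ distinct modulo $d^{-1}\mathbb Z$. Each $A_{Q,\lambda,l}$ is the sum of a formal series, and we discard the terms in which this series is zero. Off finitely many rays one of the exponentials dominates the others by more than any power of $x$. Its coefficient has the form
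\[
x^{\tau}(\log x)^l\Bigl(\sum_j\gamma_jn^{i\beta_j/\alpha}z^{i\beta_j}+o(1)\Bigr)
\]
with real $\tau$, distinct real $\beta_j$ and $\gamma_j\ne0$. As $n$ varies, the sums in brackets stay in a compact family of holomorphic functions that does not contain zero. Hence $\val a=0$. So $R_U$ is a WKB ring, and $w$ is a WKB weight.

Choose a point of continuity $s\in(1,2)$ of $N$. By Corollary~\ref{cor} and \eqref{trunc}, $k(ns)/n\to N(s)$. Since $k$ is monotone,
\[
k(\sigma)/\sigma\to b=N(s)/s<\infty .
\]

\subsection{Positivity of the limit}

We have to prove that $b>0$. Let $r$ have degree $k(\sigma)$ and $\|f-r\|_{\R_+}\le2e^{-\sigma}$. Define $X$ by $cX^\alpha=\sigma$. Then $|r|\le Ce^{-\sigma}$ on $[X,2X]$.

By the minimum modulus theorem \cite[Chapter I]{Le}, for large $X_1$ we have $\log|f|\ge-C_1X_1^\alpha$ on at least half of $[0,X_1]$. Take $X_1=\varepsilon X$, where $\varepsilon<1$ and $C_1\varepsilon^\alpha\le c/2$. For large $\sigma$ we get $|r|\ge e^{-\sigma/2}/2$ on a set of length $\varepsilon X/2$.

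So the distance in $L^1[0,2X]$ from $\log|r|$ to the constants is at least $\frac12\varepsilon X(\sigma/2-C)$. For each function $\log|x-a|$ this distance is at most $CX$, uniformly in $a\in\C$. Hence $k(\sigma)\ge c''\sigma$ for large $\sigma$. Theorem~\ref{thmA} is proved. Near-best approximants are obtained by rescaling those of Theorem~\ref{main}(b).

\subsection{Proof of Theorem~\ref{thmB}}

Approximating each term of \eqref{sum} with degree $[k/m]$ gives $\rho(f)\le\rho_*^{1/m}$. We turn to the lower bound. The constants below depend only on $m$, and $n$ is large.

Let $\Gamma$ and $f_n^0$ be the contour and the integrals of Section~\ref{half} for $e^{-x}$. Put
\[
f_{n,j}(z)=c_jf_n^0(\lambda_jz),\qquad F_n=\sum_jf_{n,j},\qquad g_j(z)=g(\lambda_jz,-1).
\]
Choose $g_0\in(0,1)$ with $g(\cdot,-1)>2g_0$ on $\Gamma$, and fix $\varepsilon<g_0$. The compact sets $\{g_j\ge\varepsilon e^{-1/\varepsilon}\}$ are dilates of one compact subset of $\C\setminus\{0\}$. So they are disjoint when the ratios $\lambda_{j+1}/\lambda_j$ are large enough.

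There is a rational function $r$ of degree at most $k(n)\le Cn$ with $\|F_n-r\|_{\R_+}\le3e^{-n}$. Let $n\nu$ be the counting measure of its poles. The maximum principle gives $\log|r|\le nV^\nu+\log\|r\|_{\R_+}$ in $\Omega$. Also $|F_n|\le e^{Cn}$ on the curves $g_i=g_0$. A second application of the maximum principle gives
\begin{equation}\label{two}
\frac1n\log|F_n-r|\le-1+o(1)+V^\nu+C\sum_ig_i\qquad\text{where all }g_i<g_0 .
\end{equation}

Map $\Omega$ onto the unit disc so that $g_j=-\log|\zeta|$. If $g_j(a)=t'$, then
\[
\max_{g_j(z)=t}g(z,a)=\log\frac{\sinh\frac12(t+t')}{\sinh\frac12|t-t'|}\le t+\log\Bigl|\frac{t+t'}{t-t'}\Bigr| .
\]
The integral of the right side over $(0,1)$ with respect to $dt/t$ is at most $1+\pi^2/2$. So there is $t_j\in(\varepsilon e^{-1/\varepsilon},\varepsilon)$ such that $V^\nu\le C\varepsilon$ on the curve $\gamma_j=\{g_j=t_j\}$. On this curve all $g_i$ are less than $\varepsilon$. By \eqref{two}, $|F_n-r|\le e^{-n(1-C\varepsilon)}$ there.

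On $\R_+$ the Cauchy integral of $F_n-r$ over $\gamma_j$ equals $f_{n,j}-r_j$, where $r_j$ is the sum of the principal parts of $r$ inside $\gamma_j$. Hence $r_j$ approximates $c_je^{-n\lambda_jx}$ within $e^{-n(1-C\varepsilon)+o(n)}$. The interiors of the $\gamma_j$ are disjoint, so \eqref{ninth} yields
\[
k(n)\ge\sum_j\deg r_j\ge\frac{mn\,(1-C\varepsilon-o(1))}{\log(1/\rho_*)} .
\]
Since $k(n)/n\to1/\log(1/\rho(f))$ and $\varepsilon$ is arbitrary, the theorem follows.

\section{Proof of the main theorem}\label{proofs}

\subsection{Lemma on filtrations}

Let $W$ be a vector space of finite dimension $m$ over a field $\F$. A \emph{filtration} is a function $u:W\setminus\{0\}\to\R$, with $u(0)=-\infty$, such that
\[
u(c\xi)=u(\xi)\quad(c\in\F\setminus\{0\}),\qquad u(\xi+\eta)\le\max(u(\xi),u(\eta)).
\]
The sets $\{u\le t\}$ form a flag of subspaces. A basis is \emph{adapted} to $u$ if each of these subspaces is spanned by a part of it. Put
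\[
\det u=\min\sum_{i=1}^mu(\xi_i),
\]
where the minimum is over all bases. We use three facts from linear algebra. The minimum is attained at every adapted basis. Any two flags have a common adapted basis. For a subspace $W'$, the number $\det u$ is the sum of $\det(u|_{W'})$ and the determinant of the filtration $\min_{\eta\in W'}u(\xi+\eta)$ on $W/W'$.

\begin{lemma}\label{filt}
Let $\F$ be countable. Suppose that $u(z,\cdot)$ is a filtration of $W$ for every $z$ in a disc $D$. Suppose that for each $\xi\ne0$ the function $u(\cdot,\xi)$ is subharmonic and $|u(\cdot,\xi)|\le C$. Then $d(z)=\det u(z,\cdot)$ is subharmonic.
\end{lemma}

\begin{proof}
Fix a disc $D'\Subset D$ and put
\[
u_j(z,\xi)=\sup_{\zeta\in D}\bigl(u(\zeta,\xi)-j|z-\zeta|^2\bigr),\qquad z\in D'.
\]
This is a filtration for each $z$. The function $u_j(z,\xi)+j|z|^2$ is convex, being a supremum of affine functions. In particular $u_j$ is continuous. Only the points with $j|z-\zeta|^2\le2C$ matter. So for large $j$ the function $u_j(\cdot,\xi)$ is a continuous supremum of translates of subharmonic functions, and is subharmonic.

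By upper semicontinuity $u_j$ decreases to $u$. Hence $d_j=\det u_j$ decreases to $d$, and it is enough to prove that $d_j$ is subharmonic.

Let $z\pm y\in D'$. Choose a basis $(\xi_i)$ adapted to both $u_j(z+y,\cdot)$ and $u_j(z-y,\cdot)$. Then
\begin{align*}
d_j(z+y)+d_j(z-y)&=\sum_i\bigl(u_j(z+y,\xi_i)+u_j(z-y,\xi_i)\bigr)\\
&\ge2\sum_iu_j(z,\xi_i)-2mj|y|^2\ \ge\ 2d_j(z)-2mj|y|^2 .
\end{align*}
So $d_j+mj|z|^2$ is bounded and midpoint convex, hence convex. It follows that $\Delta d_j$ is a measure with nonnegative singular part. By Alexandrov's theorem \cite[Section 6.4]{EG}, $d_j$ has a second-order Taylor expansion almost everywhere, and the trace of this pointwise Hessian is the density of the absolutely continuous part of $\Delta d_j$.

The disc $D'$ is covered by the countably many sets
\[
\Bigl\{z:\ d_j(z)=\sum_iu_j(z,\xi_i)\Bigr\},
\]
one for each basis. At a density point of such a set where both sides have second-order expansions, their Hessians agree. The right side is subharmonic, and is convex up to a quadratic term. So the trace of its Hessian is nonnegative almost everywhere. Thus $\Delta d_j\ge0$.
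\end{proof}

\subsection{Proof of Theorem~\ref{thmD}}

Locally $M$ is countable. So at almost every point all the relations in Definition~\ref{Snorm}(i) hold at once. At such a point, for every $\xi\ne0$,
\begin{equation}\label{dform}
\delta=u_\xi+\inf\{u_\eta:\ \eta\wedge\xi=1\}.
\end{equation}
To see this, call the infimum $\beta$. It is finite by (i), and clearly $\delta\le u_\xi+\beta$. Choose $\eta$ with $\eta\wedge\xi=1$ and $u_\eta\le\beta+\varepsilon$. For $\kappa=a\eta+b\xi$ we have $\val a+\beta\le u_\kappa$ by the definition of $\beta$. Therefore
\[
\val b+u_\xi\le\max(u_\kappa,\ \val a+u_\eta)\le u_\kappa+\varepsilon .
\]
If $\kappa'=a'\eta+b'\xi$ is a second vector, it follows that
\[
\val{\kappa\wedge\kappa'}=\val{ab'-a'b}\le u_\kappa+u_{\kappa'}-\beta-u_\xi+\varepsilon .
\]
This proves \eqref{dform}.

Now take a small disc $D\Subset U$ with a branch $p$ such that $u_p,u_q\le C$ in $D$. Condition (i) gives
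\begin{equation}\label{gauss}
\bigl|u_{ap+bq}-\max(\val a,\val b)\bigr|\le C .
\end{equation}
Let $R=R_U$ and let $\F$ be the field of fractions of $R_0$. It is countable, and $\val c=0$ for its nonzero elements. Since $R_h=R_0t_h$, the ring $L=\F R$ has the basis $(t_h)_{h\in\mathcal H}$ over $\F$. For a finite set $J\subset\mathcal H$ put
\[
L_J=\bigoplus_{h\in J}\F t_h,\qquad W_J=L_Jp\oplus L_Jq .
\]
For $\xi\in W_J\setminus\{0\}$ the functions $u_\xi$ are subharmonic by (ii) and uniformly bounded by \eqref{gauss}. An inequality between subharmonic functions that holds almost everywhere holds everywhere. So they define a filtration of $W_J$ at every point of $D$. The functions $h$ are harmonic, and Lemma~\ref{filt} shows that
\[
\delta_J=\frac1{|J|}\Bigl(\det(u|_{W_J})-2\sum_{h\in J}h\Bigr)
\]
is subharmonic. The basis $t_hp,\ t_hq$ gives $\delta_J\le2C$.

The group $\mathcal H$ is countable and abelian. So it has finite subsets $J_l$ such that
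\[
|(J_l+h)\setminus J_l|=o(|J_l|)\qquad\text{for every }h\in\mathcal H;
\]
one takes large boxes in an exhausting sequence of finitely generated subgroups. We show that almost everywhere $\delta_{J_l}\ge\delta$ and $\delta_{J_l}\to\delta$. Dominated convergence then gives $\Delta\delta\ge0$, which is the assertion.

Fix a point at which all the relations above hold and the functions $h\in\mathcal H$ take distinct values. Almost every point has these properties. By \eqref{dform},
\[
\delta=u_q+\beta,\qquad\beta=\inf_{a\in K}u_{p+aq}.
\]
On the subspace $L_Jq$ the determinant of $u$ is $\sum_{h\in J}(h+u_q)$. On the quotient $W_J/L_Jq$ the class of $ap$ has value at least $\val a+\beta$. So the determinant of the quotient is at least $\sum_{h\in J}(h+\beta)$. Hence $\delta_J\ge\delta$.

For the opposite bound we note that $L$ is dense in $K$ for the valuation at our point. Indeed, a nonzero element of $L$ has a single dominant term. So it has the form $ct_h(1-b)$ with $c\in\F$, $b\in L$ and $\val b<0$. Its inverse is the limit of the elements $(ct_h)^{-1}(1+b+\dots+b^i)$ of $L$.

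Given $\varepsilon>0$, we can therefore find $a\in L$ with $u_{p+aq}\le\beta+\varepsilon$. Form a basis of $W_{J_l}$ by taking, for each $h\in J_l$, the vector $t_hq$ and the vector
\[
t_h(p+aq)\ \text{ if }t_ha\in L_{J_l},\qquad t_hp\ \text{ otherwise}.
\]
Since $a$ has finitely many terms, the second case occurs for $o(|J_l|)$ indices $h$. Thus $\limsup\delta_{J_l}\le u_q+\beta+\varepsilon$. Theorem~\ref{thmD} is proved.

\subsection{Uniqueness}

Let $u$ be an $S$-norm. Then $0\le\delta\le u_p+u_q$ almost everywhere. By (iii) the defect is bounded, so it extends subharmonically across $e$. It also tends to zero at $\partial\Omega$. Hence $\delta=0$.

If $u$ and $u'$ are $S$-norms of level $s$, then so is $\tilde u_\xi=\max(u_\xi,u'_\xi)$. Formula \eqref{dform} for $\tilde u$ and for $u$ gives
\[
\tilde u_\xi=-\inf_{\eta\wedge\xi=1}\tilde u_\eta\le-\inf_{\eta\wedge\xi=1}u_\eta=u_\xi .
\]
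So $u'\le u$, and by symmetry $u'=u$.

\subsection{Existence}

Let $\chi:\D\to\Omega$ be the universal covering by the unit disc, with covering group $G$. Since $E$ is not polar, $\chi$ has nontangential limits almost everywhere, and they lie in $\partial\Omega$. On the unit circle consider the $G$-invariant matrix function
\[
T_n=\begin{pmatrix}e^{ns/2}&e^{ns/2}f_n\circ\chi\\0&e^{-ns/2}\end{pmatrix}.
\]
It is bounded together with its inverse. We apply the Wiener--Masani factorization theorem \cite{WM} to $T_n^*T_n$. It gives a holomorphic matrix $Y_n$ in $\D$, bounded together with its inverse, such that $T_nY_n$ is unitary almost everywhere on the circle. This matrix is unique up to a constant unitary right factor. Hence
\[
Y_n\circ\gamma=Y_n\,\varrho_n(\gamma),\qquad\gamma\in G,
\]
with unitary matrices $\varrho_n(\gamma)$. By the maximum principle, $|\det Y_n|=1$ and $\|Y_n\|\le e^{Cn}$.

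For a row vector $\xi$ defined locally in $\Omega$, the Euclidean length $|\xi Y_n|$ is thus a well defined function. (For a sequence $\xi$ we use its $n$-th term.) Its logarithm is subharmonic if $\xi$ is holomorphic. Hadamard's inequality gives
\begin{equation}\label{had}
|\xi\wedge\eta|\le|\xi Y_n|\,|\eta Y_n| .
\end{equation}

Write $g=g(\cdot,z_0)$ for a fixed $z_0\in\Omega$. Choose $g_0>0$ with $g>2g_0$ on $\Gamma$. We claim that
\begin{equation}\label{bounds}
|qY_n|\le e^{ns/2}\ \text{ in }\Omega,\qquad|pY_n|\le e^{n(-s/2+C_0g)}\ \text{ in }\{g<g_0\}.
\end{equation}
The boundary values of the left sides are $e^{ns/2}$ and $e^{-ns/2}$. This gives the first inequality. For the second, take $C_0$ so large that
\[
\max\bigl(0,\ \log|pY_n|+ns/2-C_0ng\bigr)
\]
vanishes where $g_0\le g\le2g_0$, and extend this function by zero to $\{g>2g_0\}$. Its lift to $\D$ is bounded and subharmonic, with zero boundary values almost everywhere. So it is zero.

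Let $p$ be a branch in $D\subset U$, and let $\xi=ap+bq\ne0$ with $a,b\in R_U$. The functions $n^{-1}\log|\xi Y_n|$ are subharmonic and locally bounded above. By \eqref{had} they are at least $n^{-1}\log\max(|a_n|,|b_n|)-C$. So they form a precompact sequence in $L^1_{\rm loc}(D)$. We cover $\Omega\setminus e$ by countably many such discs and use a diagonal argument. Every subsequence then has a further subsequence along which
\begin{equation}\label{limit}
u_\xi=\lim\frac1n\log|\xi Y_n|
\end{equation}
exists locally in measure for all nonzero local sections $\xi$ of $M$.

Condition (i) follows from the triangle inequality and \eqref{had}. Condition (ii) follows from the precompactness. Condition (iii) follows from \eqref{bounds} and from $|f_n(z)|\le e^{Cn}/\dist(z,\Gamma)$. Thus $u$ is an $S$-norm. By uniqueness, \eqref{limit} holds along the whole sequence. In particular the nonnegative superharmonic functions
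\[
v_n=\frac s2-\frac1n\log|qY_n|
\]
converge to $V^{\mu_s}$ in $L^1_{\rm loc}(\Omega)$. This also shows that $\mu_s$ does not depend on the choice of $K$. By \eqref{had} and \eqref{bounds},
\begin{equation}\label{Vsmall}
V^{\mu_s}\le C_0g\quad\text{in }\{g<g_0\}.
\end{equation}

Since $\Omega$ is regular, the sets $\{g\ge t\}$, $t>0$, are compact. Let $\sigma_t$ be the measure on $\{g=t\}$ with $V^{\sigma_t}=\min(g/t,1)$. Its mass is $1/t$. For every positive measure $\nu$ in $\Omega$,
\begin{equation}\label{mass}
\int V^\nu\,d\sigma_t=\int\min(g/t,1)\,d\nu\ \uparrow\ \nu(\Omega)\qquad\text{as }t\downarrow0 .
\end{equation}
Together with \eqref{Vsmall} this gives $N(s)\le C_0$.

\subsection{Lower bound for the degree}

Let $r_n$ satisfy \eqref{err}, and let $n\nu_n$ be the counting measure of its poles. The function
\[
\log|(1,r_n)Y_n|-nV^{\nu_n}
\]
is subharmonic and bounded above in $\Omega$. Since $(1,r_n)=p+(r_n-f_n)q$, the boundary values of its lift to $\D$ are at most $-ns/2+o(n)$. So the same bound holds in $\Omega$. We have $(1,r_n)\wedge q=1$, and \eqref{had} yields
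\[
v_n\le V^{\nu_n}+o(1)\quad\text{uniformly in }\Omega .
\]
Convergence of superharmonic functions in $L^1_{\rm loc}$ implies $\liminf v_n\ge V^{\mu_s}$ at every point. By Fatou's lemma and \eqref{mass},
\[
\int V^{\mu_s}d\sigma_t\le\liminf\int V^{\nu_n}d\sigma_t\le\liminf\frac{\deg r_n}n .
\]
Letting $t\to0$ we obtain (a). The argument applies equally to any subsequence.

\subsection{Construction of approximants}

First we remove the monodromy of $Y_n$. Since $\Omega$ has a Green function, the orbit $G0$ is a Blaschke sequence. Let $B$ be a bounded holomorphic function in $\D$ with $B(0)=1$ that vanishes on the rest of this orbit. The Poincar\'e series
\[
Z_n(\zeta)=\sum_{\gamma\in G}\varrho_n(\gamma)\,B(\gamma\zeta)\,\gamma'(\zeta)^2
\]
converge and are locally bounded uniformly in $n$. Also $Z_n(0)=I$. Hence $n^{-1}\log|\det Z_n|\to0$ in $L^1_{\rm loc}(\D)$. The matrix
\[
X_n=\frac{Y_nZ_n}{\chi'^{\,2}}=\frac1{\chi'^{\,2}}\sum_{\gamma\in G}\bigl((BY_n)\circ\gamma\bigr)\,\gamma'^{\,2}
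\]
is $G$-invariant, so it is a holomorphic matrix function in $\Omega$. By the properties of $Z_n$, we have $n^{-1}\log|qX_n|\to u_q$ in $L^1_{\rm loc}(\Omega)$.

For a nonzero row $y$, the mean of $\log(|y|/|yc|)\ge0$ over unit columns $c\in\C^2$ is an absolute constant. Apply this to $y=qX_n(z)$ and integrate over $\Omega$ with respect to spherical area. We find unit columns $c_n$ such that the holomorphic functions $Q_n=qX_nc_n$ satisfy
\begin{equation}\label{Q}
\frac1n\log|Q_n|\to\frac s2-V^{\mu_s}\quad\text{in }L^1_{\rm loc}(\Omega).
\end{equation}
In particular, the counting measures of the zeros of $Q_n$, divided by $n$, converge vaguely in $\Omega$ to $\mu_s$. Put
\[
\tilde r_n=-\frac{(1,0)X_nc_n}{Q_n},\qquad\text{so that}\qquad f_n-\tilde r_n=\frac{pX_nc_n}{Q_n}.
\]

Fix $\tau<g_0/2$ and a closed interval of regular values of $g$ in $(\tau,2\tau)$. Subharmonic functions that converge in $L^1_{\rm loc}$ also converge in one-dimensional Hausdorff content on compact sets \cite[Section 2.7]{Az}. So the part of $\{\tau\le g\le2\tau\}$ where the two sides of \eqref{Q} differ by more than $\tau$ can be covered by discs whose radii have sum $o(1)$. The function $g$ is Lipschitz there. Hence for large $n$ some level $\{g=t_n\}$, with $t_n$ in the chosen interval, avoids this exceptional set. On this level \eqref{bounds} and \eqref{Vsmall} give
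\[
|f_n-\tilde r_n|\le\exp\bigl(-ns+(4C_0+1)\tau n+O(1)\bigr).
\]

Let $r_n$ be the sum of the principal parts of $\tilde r_n$ in $\{g>t_n\}$. This open set contains $\Gamma$, so for $x\in E$
\[
f_n(x)-r_n(x)=\frac1{2\pi i}\oint_{g=t_n}\frac{f_n(z)-\tilde r_n(z)}{x-z}\,dz .
\]
The curves have bounded length and stay away from $E$. Therefore
\[
\limsup\|f_n-r_n\|_E^{1/n}\le e^{-s+(4C_0+1)\tau}.
\]
The poles of $r_n$ are among the zeros of $Q_n$ in the compact set $\{g\ge\tau\}$. The number of these zeros is at most $(N(s)+o(1))n$.

Now let $\tau=\tau_n\to0$ slowly. Then \eqref{err} holds, and the normalized counting measures $\nu_n'$ of the zeros of $Q_n$ in $\{g\ge\tau_n\}$ have mass at most $N(s)+o(1)$. So $\nu_n'\to\mu_s$ weak-star. The normalized counting measures $\nu_n$ of the poles of $r_n$ satisfy $\nu_n\le\nu_n'$. By (a) their mass is at least $N(s)-o(1)$. Hence $\nu_n\to\mu_s$ and $n^{-1}\deg r_n\to N(s)$. This proves (b) and completes the proof of Theorem~\ref{main}.

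\end{document}
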